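\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qq}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\End}{End}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{K\"ahler classes on rigid varieties and Hodge symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

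\begin{abstract}
We prove Hodge symmetry in all degrees for a proper rigid analytic variety with smooth projective reduction $Y$, provided that $H^2(Y,W\cO_Y)$ is finitely generated. This hypothesis cannot be dropped: every non-ordinary abelian variety gives rise to a counterexample. The proof constructs a $p$-adic substitute for a K\"ahler class. We also construct such classes in several situations where nothing is assumed about slopes.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field $\kappa$, and put $W=W(\kappa)$ and $K_0=W[1/p]$. Let $\cX$ be a smooth proper formal scheme over $\cO_K$ whose special fiber $Y$ is projective and geometrically connected of dimension $d$. We write $X$ for its rigid generic fiber, which need not be algebraic, and $h^{i,j}=\dim_K H^j(X,\Omega^i_X)$.

Hansen and Li proposed projective reduction as a non-archimedean counterpart of the K\"ahler condition. They proved that it implies $h^{1,0}=h^{0,1}$, even when the reduction is singular, and asked whether it implies $h^{i,j}=h^{j,i}$ in general (\cite[Question 1.3]{HL}, see also \cite[Conjecture 2.4]{ICM}). Petrov \cite{Pet} showed that this can fail in every degree $i+j\geq 3$, already for $X$ as above. The problem is therefore to find out what governs the failure.

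Achinger \cite{Ach} proved Hodge symmetry for good ordinary reduction and for certain totally degenerate reductions. Joshi \cite{Jos} has a related result for Hodge--Witt varieties in characteristic $p$. In these theorems a hypothesis on each cohomology group makes its Hodge numbers a function of its Frobenius slopes, and the slopes are symmetric. We show that a hypothesis on a single group in degree two is enough.

Say that $Y$ has \emph{finite height} if $H^2(Y,W\cO_Y)$ is a finitely generated $W$-module. When the formal Brauer group of $Y$ is a smooth formal group, this means that it has finite height in the usual sense.

\begin{thm}[Main Theorem]\label{main}
Assume that $Y$ has finite height.
\begin{enumerate}
\item We have $h^{i,j}(X)=h^{j,i}(X)$ for all $i,j$.
\item There is a class $\omega\in H^1(X,\Omega^1_X)$ such that
\[
\omega^{d-i-j}\colon H^j(X,\Omega^i_X)\longrightarrow H^{d-i}(X,\Omega^{d-j}_X)
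\]
is an isomorphism whenever $i+j\leq d$.
\item For every $n$, the semisimplification of the $G_K$-representation $H^n_{\et}(X_{\overline K},\Q_p)$ admits a perfect equivariant $(-1)^n$-symmetric pairing with values in $\Q_p(-n)$.
\end{enumerate}
\end{thm}

\begin{rmk}
\leavevmode
\begin{enumerate}
\item Ordinary, Hodge--Witt and Frobenius split varieties all have finite height. Frobenius split varieties need be neither ordinary nor Hodge--Witt \cite{JR}. The theorem assumes nothing about $p$, the ramification of $K$, torsion in cohomology, or the slopes in degrees other than two.
\item The proof uses the hypothesis only through the equality
\begin{equation}\label{touch}
h^{0,2}(X)=m(Y)\coloneqq\sum_{\lambda<1}(1-\lambda),
\end{equation}
where $\lambda$ runs over the slopes of $H^2_{\cris}(Y/W)$, with multiplicity. In general $h^{0,2}(X)\geq m(Y)$, and Hodge symmetry can fail when the difference is $1$ (Example~\ref{one}).
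\item The argument carries over to a strictly semistable model with projective special fiber if one grants Kato's log hard Lefschetz conjecture \cite[Conjecture 2.2]{Ach}. We do not prove that conjecture. In particular we do not settle whether $h^{2,0}=h^{0,2}$ for singular projective reduction.
\end{enumerate}
\end{rmk}

For varieties built from abelian varieties, the height marks the exact boundary. If $A$ is an abelian variety, we call \emph{$A$-flat} any quotient $B/\Gamma$, where $B$ is isogenous to a power of $A$ and $\Gamma$ is a finite group acting freely on the variety $B$.

\begin{thm}\label{sharp}
Let $\kappa$ be algebraically closed and let $A$ be an abelian variety over $\kappa$. The following are equivalent:
\begin{enumerate}
\item $A$ is ordinary.
\item Every $A$-flat variety has finite height.
\item Hodge symmetry holds for $X$ whenever $Y$ is $A$-flat.
\end{enumerate}
\end{thm}

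Even in infinite height, a counterexample has to be very special. When $\kappa=\mathbb{F}_q$, let $N\subset H^2_{\cris}(Y/W)\otimes\overline K$ be the sum of the generalized eigenspaces of the $q$-Frobenius whose eigenvalue is $q$ times a root of unity. The Tate conjecture predicts that $N$ is spanned by the geometric N\'eron--Severi group.

\begin{thm}\label{other}
Whatever the height of $Y$, conclusions (1) and (2) of Theorem~\ref{main} hold in each of the following cases.
\begin{enumerate}
\item The field $\kappa$ is finite, and no nontrivial torus in $\mathrm{GL}(N)$ preserves the intersection form $x\mapsto x^d$. This holds, for instance, if $\dim N=1$.
\item For some $x\in H^1(X,\Omega^1_X)$, contraction with $x$ maps $H^1(X,T_X)$ onto $H^2(X,\cO_X)$.
\item $H^0(X,\Omega^2_X)$ is spanned by an everywhere nondegenerate form, and $b_2(X)\geq 3$.
\end{enumerate}
\end{thm}

The idea common to Theorems~\ref{main} and~\ref{other} is the following. The crystalline class of an ample line bundle on $Y$ satisfies hard Lefschetz, but it is usually not in the first step of the Hodge filtration. We move it there without losing the Lefschetz property. The new class need not be the class of a line bundle, but it plays the role of a K\"ahler class.

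Ordinary abelian varieties have canonical lifts, and K3 surfaces of finite height have quasi-canonical lifts \cite{NO}. These lifts are projective. Part (3) of the Main Theorem can be seen as a cohomological trace of such a lift, and it suggests the following.

\begin{qq}
If $Y$ has finite height, is $X$ deformation equivalent to a projective variety?
\end{qq}

\section{Preliminaries}

Put $D^n=H^n_{\cris}(Y/W)[1/p]$ and $D=\bigoplus_n D^n$. For a field $B\supset K_0$ we write $D_B=D\otimes_{K_0}B$. We call $x\in D^2_B$ a \emph{Lefschetz class} if $x^r\colon D_B^{d-r}\to D_B^{d+r}$ is bijective for all $r\geq0$. This is a Zariski open condition on $x$.

We write $D^n=\bigoplus_\lambda D^n_\lambda$ for the slope decomposition. It is compatible with cup products. For a filtered $\varphi$-module $E$, let $t_N(E)$ be the sum of its slopes and let $t_H(E)=\sum_i i\dim\gr^iE_K$. We collect the known results that we need.

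\begin{thm}\label{known}
\leavevmode
\begin{enumerate}
\item The algebra $D$ satisfies Poincar\'e duality, with $D^{2d}=K_0(-d)$. The first Chern class $\eta\in D^2$ of an ample line bundle on $Y$ is a Lefschetz class, and $\varphi\eta=p\eta$.
\item There is an isomorphism of graded algebras $D_K\cong H^*_{\dR}(X/K)$. The associated graded algebra for the Hodge filtration is $\bigoplus H^j(X,\Omega^i_X)$.
\item With this filtration, $D^n=D_{\cris}(H^n_{\et}(X_{\overline K},\Q_p))$ is admissible. In particular $t_H(D^n)=t_N(D^n)$, and $t_H(E)\leq t_N(E)$ for each $\varphi$-stable $E\subset D^n$ with the induced filtration. If equality holds, then $E$ is admissible.
\item We have $H^j(Y,W\cO_Y)[1/p]\cong D^j_{<1}$, with $V$ acting as $p\varphi^{-1}$. The module $H^j(Y,W\cO_Y)$ is $V$-adically complete, and its $V$-power torsion has finite length.
\end{enumerate}
\end{thm}

For (1) see \cite{Ber} and \cite{KM}; hard Lefschetz extends from finite to perfect fields by specialization (see \cite{Mor}). Part (2) is \cite{BO} together with \cite[Theorem 8.4]{Sch}. Part (3) is \cite[Theorem 1.1]{BMS} together with \cite{Fon}. For (4) see \cite[\S5]{Ser} and \cite[II.3.5]{Ill}. We fix $\eta$ as in (1) from now on.

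\begin{defn}
A \emph{K\"ahler class} on $X$ is a Lefschetz class which lies in $\Fil^1H^2_{\dR}(X/K)$.
\end{defn}

Since $K$ is infinite, $X$ has a K\"ahler class as soon as $\Fil^1D^2_{\overline K}$ contains a Lefschetz class. The next proposition extends an argument of Fontaine and Messing \cite[I.4.4]{FM}. The point is that the class need not be compatible with Frobenius.

\begin{prop}\label{kahler}
If $X$ has a K\"ahler class, then conclusions (1) and (2) of Theorem~\ref{main} hold.
\end{prop}

\begin{proof}
Let $\widetilde\omega$ be a K\"ahler class and let $\omega$ be its image in $H^1(X,\Omega^1_X)$. Fix $r\geq0$ and put $b=\dim D^{d-r}$. The bijection $\eta^r\colon D^{d-r}\to D^{d+r}$ raises all slopes by $r$, so Theorem~\ref{known}~(3) gives
\[
t_H(D^{d+r})=t_N(D^{d+r})=t_N(D^{d-r})+rb=t_H(D^{d-r})+rb.
\]
Equivalently,
\[
\sum_{i\in\Z}\bigl(\dim\Fil^{i+r}D^{d+r}_K-\dim\Fil^iD^{d-r}_K\bigr)=0.
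\]
The bijection $\widetilde\omega^r$ maps $\Fil^iD^{d-r}_K$ into $\Fil^{i+r}D^{d+r}_K$. So each term of the sum is nonnegative, hence zero. Thus $\widetilde\omega^r$ identifies the two filtrations, and passing to graded pieces gives (2).

By (2) and Serre duality, $h^{i,j}=h^{d-j,d-i}=h^{j,i}$ for $i+j\leq d$. The case $i+j>d$ follows by Serre duality again.
\end{proof}

\section{Proof of the Main Theorem}

We first compare the coherent cohomology of $X$ with the Witt vector cohomology of $Y$. The usual bound by $\dim H^2(Y,\cO_Y)$ is too weak when there is torsion, so we use semicontinuity over Fontaine's ring $A_{\inf}$, in the spirit of \cite{BMS}.

\begin{lemm}\label{witt}
For all $j\geq0$ and $n\geq1$ we have
\[
\len_W H^j(Y,W_n\cO_Y)\geq n\,h^{0,j}(X).
\]
\end{lemm}

\begin{proof}
Let $C$ be the completion of $\overline K$, with residue field $\overline\kappa$, and let $R=W(\cO_C^\flat)$. This is a local domain. For $i\geq0$ the surjection $\theta\varphi^i\colon R\to\cO_C$ has kernel generated by
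\[
\xi_i=p-[p^\flat]^{1/p^i}.
\]
The $\xi_i$ are pairwise non-associate prime elements, and each of them maps to $p$ in $W(\overline\kappa)$. There is a homomorphism $\theta_n\colon R\to W_n(\cO_C)$ with $\theta_n([x])=[x^\sharp]$, whose ghost components are $\theta\varphi^i$ for $0\leq i<n$ \cite[\S3.1]{BMS}. It is compatible with the projection $W(\overline\kappa)\to W_n(\overline\kappa)$.

Regard $Q=\mathrm{R}\Gamma(\cX_{\cO_C},W_n\cO)$ as a complex of $R$-modules through $\theta_n$. The Verschiebung filtration has graded pieces
\[
Q_i=\mathrm{R}\Gamma(\cX,\cO)\otimes^L_{\cO_K}\cO_C\qquad(0\leq i<n),
\]
where $R$ acts through $\theta\varphi^i$. Each $Q_i$ is perfect over $R/\xi_i$, hence over $R$. So we may represent $Q$ by a bounded complex of finite free $R$-modules. The natural map
\[
Q\otimes^L_RW(\overline\kappa)\longrightarrow \mathrm{R}\Gamma(Y_{\overline\kappa},W_n\cO)
\]
is a quasi-isomorphism. Indeed $(R/\xi_i)\otimes^L_RW(\overline\kappa)=\overline\kappa$, so on graded pieces this is base change for coherent cohomology.

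The complex $Q$ is acyclic over the fraction field of $R$ and over $W(\overline\kappa)[1/p]$. Therefore the differential $a\colon Q^{j-1}\to Q^j$ has the same rank $r$ over these two fields, namely an alternating sum of ranks of terms of $Q$. Suppose that $S$ is an $R$-algebra which is a discrete valuation ring, and that $Q$ is acyclic over its fraction field. Then $H^j(Q\otimes S)$ is the torsion submodule of the cokernel of $a\otimes S$. Its length is the least valuation of an $r\times r$ minor of $a$.

For $0\leq i<n$, take $S$ to be the $\xi_i$-adic completion of $R[1/p]$. It has uniformizer $\xi_i$ and residue field $C$, and the other $\xi_{i'}$ are units in it. So $Q\otimes S=Q_i\otimes^L S$, and its $j$-th cohomology has length $h=h^{0,j}(X)$. Hence every $r\times r$ minor of $a$ is divisible by $\xi_i^h$ in $S$. Since $R/\xi_i\to S/\xi_i$ is injective, the minor is divisible by $\xi_i^h$ in $R$. It is therefore divisible by $(\xi_0\cdots\xi_{n-1})^h$, and its image in $W(\overline\kappa)$ is divisible by $p^{nh}$.

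Taking $S=W(\overline\kappa)$ now proves the inequality for $Y_{\overline\kappa}$. The length is unchanged by the extension $W\to W(\overline\kappa)$.
\end{proof}

\begin{cor}\label{upper}
If $Y$ has finite height, then $h^{0,2}(X)\leq m(Y)$.
\end{cor}

\begin{proof}
Put $M=H^2(Y,W\cO_Y)$ and consider the exact sequence
\[
0\to M/V^nM\to H^2(Y,W_n\cO_Y)\to H^3(Y,W\cO_Y)[V^n]\to0.
\]
By Theorem~\ref{known}~(4) the last term has bounded length. As $M$ is finitely generated, its torsion has finite length, and its torsion-free quotient is a lattice in $D^2_{<1}$. The cokernel of $V=p\varphi^{-1}$ on this lattice has length $m(Y)$. So the middle term has length $n\,m(Y)+O(1)$. Apply Lemma~\ref{witt} and let $n\to\infty$.
\end{proof}

The next step is a form of Katz's Hodge--Newton decomposition \cite{Katz}.

\begin{prop}\label{HN}
One always has $h^{0,2}(X)\geq m(Y)$. If equality holds, then
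\[
D^2_K=\Fil^1D^2_K+(D^2_{<1})_K,
\]
and both $D^2_{<1}$ and $E=D^2_{<1}\oplus K_0\eta$ are admissible.
\end{prop}

\begin{proof}
Let $b=\dim D^2_{<1}$, and let $e\leq h^{0,2}$ be the rank of the map
\[
(D^2_{<1})_K\longrightarrow D^2_K/\Fil^1=H^2(X,\cO_X).
\]
Then
\[
b-e=\dim\Fil^1(D^2_{<1})_K\leq t_H(D^2_{<1})\leq t_N(D^2_{<1})=b-m(Y).
\]
Thus $m(Y)\leq e\leq h^{0,2}$. If $h^{0,2}=m(Y)$, then the map is surjective and $t_H(D^2_{<1})=t_N(D^2_{<1})$. In this case we also have
\[
t_H(E)\geq\dim\Fil^1E_K\geq b+1-h^{0,2}=t_N(E).
\]
Admissibility now follows from Theorem~\ref{known}~(3).
\end{proof}

\begin{lemm}\label{triangular}
For any field $B\supset K_0$, every element of $\eta+(D^2_{<1})_B$ is a Lefschetz class.
\end{lemm}

\begin{proof}
Let $y\in(D^2_{<1})_B$. The map $\eta^r$ sends $(D^{d-r}_\lambda)_B$ bijectively onto $(D^{d+r}_{\lambda+r})_B$. The difference $(\eta+y)^r-\eta^r$ sends it into $(D^{d+r}_{<\lambda+r})_B$. So $(\eta+y)^r$ is block triangular with invertible diagonal blocks.
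\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Corollary~\ref{upper} and Proposition~\ref{HN} give the equality \eqref{touch}. By Proposition~\ref{HN} we can then find $y\in(D^2_{<1})_K$ with $\eta+y\in\Fil^1D^2_K$. By Lemma~\ref{triangular}, $\eta+y$ is a K\"ahler class. So (1) and (2) follow from Proposition~\ref{kahler}.

For (3), Poincar\'e duality lets us assume $n\leq d$. Apply Fontaine's tensor equivalence $V_{\cris}$ to the algebra $D$. We obtain a graded algebra $\mathcal V$ in $G_K$-representations, with $\mathcal V^n\cong H^n_{\et}(X_{\overline K},\Q_p)$ and $\mathcal V^{2d}=\Q_p(-d)$. It comes with an isomorphism of algebras $\mathcal V\otimes B_{\dR}\cong D_{B_{\dR}}$. The quotient $E/D^2_{<1}$ is admissible and is spanned by $\eta$, so it is $K_0(-1)$. Hence there is an exact sequence
\[
0\to V_{\cris}(D^2_{<1})(1)\to V_{\cris}(E)(1)\to\Q_p\to0
\]
whose middle term is contained in $\mathcal V^2(1)$.

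Let $G$ be the Zariski closure of the image of $G_K$ in $\mathrm{GL}(\mathcal V\oplus\Q_p(1))$. Choose a Levi decomposition $G=U\rtimes G'$ over $\Q_p$, with $U$ the unipotent radical. Since $G'$ is linearly reductive, $1\in\Q_p$ lifts to a $G'$-invariant vector $w\in V_{\cris}(E)(1)$. After trivializing the Tate twist and extending scalars to $B_{\dR}$, the vector $w$ becomes a nonzero multiple of an element of $\eta+(D^2_{<1})_{B_{\dR}}$. By Lemma~\ref{triangular} and Poincar\'e duality, the pairing
\[
\mathcal V^n\times\mathcal V^n\longrightarrow\Q_p(-n),\qquad(x,x')\longmapsto xx'w^{d-n}
\]
is perfect. It is $(-1)^n$-symmetric and $G'$-equivariant. Finally, $U$ acts trivially on every irreducible representation of $G$. So the semisimplification of $\mathcal V^n$ is the space $\mathcal V^n$ with $G_K$ acting through $G\to G/U=G'$. This proves (3).
\end{proof}

\section{Automorphisms of the cohomology ring}

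In this section we make no assumption on the height. We move $\eta$ into $\Fil^1$ by an automorphism of the algebra $H=D_{\overline K}$. Let $\mathcal G$ be the linear algebraic group of graded algebra automorphisms of $H$ which are trivial on $H^{2d}$. It preserves the set of Lefschetz classes.

\begin{lemm}\label{split}
There is a multiplicative bigrading $H^n=\bigoplus_{i+j=n}H^{i,j}$ such that $\Fil^aH=\bigoplus_{i\geq a}H^{i,j}$.
\end{lemm}

\begin{proof}
Consider the Tannakian category of admissible filtered $\varphi$-modules generated by $D$. The Hodge filtration is an exact tensor filtration on the fiber functor $E\mapsto E_{\overline K}$. Such a filtration is split by a functorial tensor grading \cite[IV.2.4]{Saa}, \cite{Zie}. The cup product $D\otimes D\to D$ is a morphism in this category, so it respects the grading.
\end{proof}

We fix such a bigrading. It identifies $H$ with the algebra $\bigoplus H^j(X,\Omega^i_X)\otimes\overline K$.

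\begin{proof}[Proof of Theorem~\ref{other}]
By Proposition~\ref{kahler}, it suffices in each case to find a Lefschetz class in $\Fil^1H^2$.

(1) Let $\mu\colon\mathbb G_m\to\mathcal G^\circ$ be the cocharacter acting on $H^{i,j}$ with weight $i-j$. Choose a square root of $q$, and let $\Phi\in\mathcal G(\overline K)$ act on $H^n$ as $q^{-n/2}$ times the $q$-Frobenius. Let $s$ be the semisimple part of a sufficiently divisible power of $\Phi$. Then $s$ lies in $\mathcal G^\circ$, and its fixed space in $H^2$ is $N$.

Choose a maximal torus $T\subset\mathcal G^\circ$ containing $s$. It commutes with $s$, so it preserves $N$. It is trivial on $H^{2d}$, so it preserves the form $x\mapsto x^d$. By hypothesis $T$ acts trivially on $N$, and in particular it fixes $\eta$. Maximal tori are conjugate, so $g\mu g^{-1}$ factors through $T$ for some $g\in\mathcal G^\circ(\overline K)$. Then $g^{-1}\eta$ is a Lefschetz class fixed by $\mu$, that is, a Lefschetz class in $H^{1,1}$.

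If $\dim N=1$, the hypothesis holds because $\eta^d\neq0$.

(2) Contraction with a class $\xi\in H^1(X,T_X)_{\overline K}$ is a derivation of $H$ of bidegree $(-1,1)$. It is nilpotent, so $\exp(\xi)$ lies in $\mathcal G(\overline K)$. Consider the morphism
\[
H^1(X,T_X)_{\overline K}\times\Fil^1H^2\longrightarrow H^2,\qquad(\xi,y)\longmapsto\exp(\xi)y.
\]
Its differential at $(0,x)$ is $(\xi,y)\mapsto\xi x+y$, which is surjective by hypothesis. So the morphism is dominant, and its image meets the nonempty open set of Lefschetz classes. If $\exp(\xi)y$ is a Lefschetz class, then so is $y$.

(3) We reduce to case (2). Let $\sigma$ span $H^{2,0}$. We have $h^{0,2}=h^{2,0}=1$, because Hodge symmetry in degree two holds for any smooth proper reduction \cite[Corollary 2.2]{Pet}. So if the hypothesis of (2) fails, every $\xi$ annihilates $H^{1,1}$.

Let $y\in H^2$ have $(2,0)$-component $a\sigma$. Then $\xi y=a\,\xi\sigma$. Since $\xi$ annihilates $H^{2d}$,
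\[
0=\xi(y^d)=d\,a\,y^{d-1}\cdot\xi\sigma.
\]
As $\sigma$ is nondegenerate, every $x\in H^{1,1}$ has the form $\xi\sigma$. Hence $y^{d-1}x=0$ whenever $a\neq0$, and then for all $y$ by density. Differentiating in $y$ and using Poincar\'e duality, we get $y^{d-2}x=0$ for all $y$. Taking $y=\eta$ gives $x=0$. So $H^{1,1}=0$ and $b_2(X)=2$, contrary to assumption.
\end{proof}

\begin{rmk}
Over $\mathbb C$, the condition in (2) is Green's criterion for a compact K\"ahler manifold with unobstructed deformations to be a limit of projective manifolds \cite[\S5.3.4]{Voi}. The argument above does not need the deformations to be unobstructed.
\end{rmk}

\section{Examples}

Now let $\kappa$ be algebraically closed. We follow the strategy of \cite{Pet}: find an action of a cyclic group on an abelian variety whose tangent representation could not occur in characteristic zero, lift it formally, and take a quotient.

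Let $\ell\neq p$ be a prime and let $\Gamma=\Z/\ell$, with generator $\gamma$. Fix a primitive $\ell$-th root of unity $\zeta\in W$, and write $[a]$ for the character $\gamma\mapsto\zeta^a$. We identify representations of $\Gamma$ over $\kappa$ with their lifts to $W$. A \emph{Dieudonn\'e lattice} in an isocrystal is a lattice $M$ with $pM\subset\varphi M\subset M$. We write $\omega_M$ for the kernel of $\varphi$ on $M/pM$. If $M=H^1_{\cris}(B/W)$ for an abelian variety $B$, then $\omega_M=H^0(B,\Omega^1_B)$, and the quotient of $M/pM$ by $\omega_M$ is $H^1(B,\cO_B)$.

\begin{lemm}\label{lattice}
Let $P$ be an isoclinic isocrystal with an action of $\Gamma$. Suppose that the characters occurring in $P$ form one coset $\Sigma$ of $\langle p\rangle\subset(\Z/\ell)^\times$, each with multiplicity $h$. Let $(r_a)_{a\in\Sigma}$ be integers with $0\leq r_a\leq h$ and $\sum r_a=t_N(P)$. Then $P$ contains a $\Gamma$-stable Dieudonn\'e lattice $M$ with $\omega_M\cong\sum r_a[a]$.
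\end{lemm}

\begin{proof}
Let $f=|\Sigma|$ and $a_0\in\Sigma$. Let $M$ have basis $e_i$, for $i\in\Z/fh$, and set
\[
\gamma e_i=\zeta^{a_0p^i}e_i,\qquad\varphi e_i=p^{u_i}e_{i+1}.
\]
Here the $u_i\in\{0,1\}$ are chosen so that $u_i=1$ for exactly $r_a$ of the $h$ indices with $a_0p^i=a$. The semilinear map $\varphi$ commutes with $\gamma$, and $\omega_M\cong\sum r_a[a]$.

The isocrystal $M[1/p]$ is isoclinic, with the same rank and slope as $P$, so the two are isomorphic. On both of them $\gamma$ has minimal polynomial $\prod_{a\in\Sigma}(t-\zeta^a)$, which is irreducible over $\Q_p$. The Skolem--Noether theorem in the central simple $\Q_p$-algebra $\End(P)$ lets us choose the isomorphism to be $\Gamma$-equivariant.
\end{proof}

\begin{lemm}\label{quotient}
Let $\Gamma$ act by group automorphisms on an abelian variety $B$, and put $U_+=H^0(B,\Omega^1_B)$ and $U_-=H^1(B,\cO_B)$. Let $\Gamma$ act on an abelian variety $A$ of dimension $g\geq1$ by translation by a point of order $\ell$. Then $Y=(B\times A)/\Gamma$ has a smooth formal lift to $W$ whose generic fiber satisfies
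\[
h^{n,0}=\sum_j\binom{g}{n-j}\dim(\wedge^jU_+)^\Gamma,\qquad
h^{0,n}=\sum_j\binom{g}{n-j}\dim(\wedge^jU_-)^\Gamma.
\]
\end{lemm}

\begin{proof}
The universal deformation ring of $B$ is a power series ring over $W$, on which $\Gamma$ acts. As $\ell\neq p$, we can choose the variables to be eigenvectors. Setting them equal to zero gives a formal abelian scheme $\mathcal B$ over $W$ to which the action lifts.

Let $\mathcal A$ be any formal lift of $A$. The point of order $\ell$ lifts to $\mathcal A$. The action on $\mathcal B\times\mathcal A$ is free, so the quotient is a smooth formal lift of $Y$. Its Hodge cohomology is the invariant part of that of $\mathcal B\times\mathcal A$ (see \cite[Lemma 4.2]{Pet}). Translations act trivially on the Hodge cohomology of $\mathcal A$, and the formulas follow from the K\"unneth formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Assume (1), and let $Y=B/\Gamma'$ be $A$-flat. Frobenius is bijective on $H^*(B,\cO_B)$. By the Hochschild--Serre spectral sequence it is bijective on $H^*(Y,\cO_Y)$, hence on each $H^*(Y,W_n\cO_Y)$, and hence on $M=H^2(Y,W\cO_Y)$. So $V^nM=p^nM$ for all $n$. Thus $M$ is $p$-adically complete and $M/pM\subset H^2(Y,\cO_Y)$, so $M$ is finitely generated. This proves (2). The Main Theorem shows that (2) implies (3).

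It remains to find a counterexample to (3) when $A$ is not ordinary. Let $g=\dim A$. Write $H^1_{\cris}(A/W)[1/p]=P'\oplus P''$, where $P'$ is simple of rank $h$ and slope $c/h$ with $0<c<h$. Put $t=p^3$, choose a prime $\ell>6t^2$, and consider the virtual representation
\[
\epsilon=\sum_a\epsilon_a[a]=[1]-[t]+[-2]-[-2t^2].
\]
The coefficients $\epsilon_a$ lie in $\{0,\pm1\}$ and have sum zero on each coset of $\langle p\rangle$.

Let $B_0=A\otimes_\Z\Z[\zeta_\ell]\cong A^{\ell-1}$, with its natural $\Gamma$-action. Its isocrystal is $(P'\oplus P'')\otimes_\Q\Q(\zeta_\ell)$. Decompose $P'\otimes\Q(\zeta_\ell)$ according to the cosets of $\langle p\rangle$, and apply Lemma~\ref{lattice} to each summand with $r_a=c+\epsilon_a$. In $P''\otimes\Q(\zeta_\ell)$ take the lattice $M''\otimes\Z[\zeta_\ell]$, where $M''\subset P''$ is any Dieudonn\'e lattice. Note that $\dim\omega_{M''}=g-c$.

The sum of these lattices is $\Gamma$-stable. It is therefore the Dieudonn\'e module of an abelian variety $B$ with $\Gamma$-action which is $p$-isogenous to $B_0$. In the notation of Lemma~\ref{quotient},
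\[
U_\pm=U\pm\epsilon,\qquad\text{where }U=g\sum_{a\neq0}[a].
\]

Put $\delta_j=\dim(\wedge^jU_+)^\Gamma-\dim(\wedge^jU_-)^\Gamma$. Clearly $\delta_0=\delta_1=0$. In terms of Adams operations,
\[
\wedge^2x=\tfrac12(x^2-\psi^2x),\qquad\wedge^3x=\tfrac16(x^3-3x\,\psi^2x+2\psi^3x).
\]
We have $\psi^2U=\psi^3U=U$, and $Uz=-gz$ for every virtual representation $z$ of dimension zero. Hence
\begin{align*}
\wedge^2U_+-\wedge^2U_-&=-2g\epsilon-\psi^2\epsilon,\\
\wedge^3U_+-\wedge^3U_-&=\tfrac13\epsilon^3+(g^2+g)\epsilon+g\,\psi^2\epsilon+\tfrac23\psi^3\epsilon.
\end{align*}
The trivial character does not occur in $\epsilon$, $\psi^2\epsilon$ or $\psi^3\epsilon$. So
\[
\delta_2=0,\qquad\delta_3=\frac13\sum_{a+a'+a''=0}\epsilon_a\epsilon_{a'}\epsilon_{a''}.
\]
As $\ell>6t^2$, a sum of three elements of $\{1,t,-2,-2t^2\}$ vanishes modulo $\ell$ only if it vanishes in $\Z$. As $t\geq8$, this happens only for the three orderings of $(1,1,-2)$. Therefore $\delta_3=1$. Lemma~\ref{quotient} now gives a lift of the $A$-flat variety $(B\times A)/\Gamma$ with
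\[
h^{3,0}=h^{0,3}+1.
\]
Base change to $\cO_K$ completes the proof.
\end{proof}

Finally we show that the equality \eqref{touch} cannot be relaxed even by one.

\begin{example}\label{one}
Let $\ell=11$, let $p$ be a primitive root modulo $11$, and let $A$ be a supersingular elliptic curve. The field $\Q(\zeta_{11})$ is totally imaginary and has local degree $10$ at $p$. So it splits the quaternion algebra $\End(A)_\Q$, and it embeds in $\End(A^5)_\Q$. Thus $\Z[\zeta_{11}]$ acts on an abelian variety isogenous to $A^5$. By Lemma~\ref{lattice} with $h=1$, a further isogeny gives an abelian variety $B$ with
\[
U_+=[1]+[2]+[3]+[4]+[10],\qquad U_-=[5]+[6]+[7]+[8]+[9].
\]
Each of the two index sets contains exactly one pair with sum zero modulo $11$. The first contains no three distinct elements with sum zero. The second contains two such triples, $\{5,8,9\}$ and $\{6,7,9\}$. So the lift of $Y=(B\times A)/\Gamma$ given by Lemma~\ref{quotient} has
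\[
h^{0,2}=1,\qquad h^{3,0}=1,\qquad h^{0,3}=3.
\]
All slopes of $H^2_{\cris}(Y/W)$ equal $1$, so $m(Y)=0$ and $h^{0,2}(X)=m(Y)+1$.
\end{example}

\end{document}
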